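# Sharp Dimension Estimates on Spherical $(s,t)$-Furstenberg Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least Hausdorff dimension of a spherical $(s,t)$-Furstenberg set in $\mathbb R^d$ for every $t$ and every $s$ above an explicit threshold $s_d<\frac{d+1}2$. It is the same as for hyperplanes. In particular, for $d\ge4$ and all $s>d-2$ it equals
$$\min\Big\{s+t,\ \frac{3s+t-d+2}{2},\ s+1\Big\}.$$
We also show that the hyperplane bound can fail for spheres whenever $s<\frac d2-1$, and that it fails for circles whenever $3s<t\le\frac32$. This disproves Liu's conjecture on circular $(s,1)$-Furstenberg sets for every $s<\frac13$.

## 1. Introduction

Fix $d\ge2$, $0<s\le d-1$ and $0<t\le d+1$. Identify a sphere in $\mathbb R^d$ with the point of $\mathbb R^{d+1}$ formed by its centre and radius. A set $F\subset\mathbb R^d$ is a *spherical $(s,t)$-Furstenberg set* if some family $K$ of spheres satisfies
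$$\dim_{\mathcal H}K\ge t\qquad\text{and}\qquad\dim_{\mathcal H}(F\cap S)\ge s\quad\text{for all }S\in K.$$
For $d=2$ these sets are called *circular*. No measurability is assumed.

The flat version of the problem was posed for lines by Wolff [21] and is now solved. Put $m=d-1-\lceil s\rceil$ and
$$\gamma_d(s,t)=\begin{cases}s,&t\le m,\\ \min\{s+t-m,\ \frac{3s+t-d+2}{2},\ s+1\},&t>m.\end{cases}$$
With hyperplanes in place of spheres, the least possible dimension is $\gamma_d(s,t)$. This is due to Orponen–Shmerkin [17] and Ren–Wang [19] for $d=2$, to Csörnyei–Stull [3] for $s>d-2$, and to Nie [13] in general. Orponen–Pyörälä–Yi [15] extended the planar theorem to transversal families of curves, a condition which excludes tangencies.

Circles can be tangent, and less is known about them. The case $s=1$ goes back to Wolff [20]; see also [8]. Liu [10] proved the bound $\max\{s+\frac t3,\ s+(2s-1)t\}$ for $t\le1$. He conjectured that for $t=1$ the sharp bound is the linear one, $\frac12+\frac32s$. Fässler–Liu–Orponen [5] and Zahl [23] obtained the sharp bound $s+t$ for $t\le s$, and [5] asks whether the circular and linear exponents always agree. Improving on [7], Xie [22] obtained the sharp bound $s+1$ for $2s+t\ge3$.

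In higher dimensions, Oberlin [14] studied unions of full spheres, and Liu [11] studied Furstenberg sets of cinematic hypersurfaces. We know of no earlier paper that reaches the middle term of $\gamma_d$ for spheres. Our main result gives the whole formula once $s$ exceeds
$$s_d:=\frac{d-1}{2}+\frac{d-1}{2\lfloor d/2\rfloor+2}.$$

**Theorem 1.1.** *Let $d\geq 2$, $s_d<s\le d-1$ and $0<t\le d+1$. Every spherical $(s,t)$-Furstenberg set $F\subset\mathbb R^d$ satisfies*
$$\dim_{\mathcal H}F\ge\gamma_d(s,t).$$

The bound is sharp by Example 1.4. We have $s_2=\frac34$, $s_3=\frac32$, $s_4=2$, and always $s_d<\frac{d+1}2$. The direct analogue of the planar problem is the range $s>d-2$, in which two spheres cannot share an $s$-dimensional set. Theorem 1.1 settles this range completely for every $d\ge4$.

For small $s$ the conclusion is false.

**Theorem 1.2.** *If $0<3s<t\le\frac32$, there is a compact circular $(s,t)$-Furstenberg set $F\subset\mathbb R^2$ with*
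$$\dim_{\mathcal H}F\le\min\Big\{\frac{8s}5+\frac{7t}{15},\ \frac{5s}2+\frac{5t}{12}\Big\}<\frac{3s+t}2=\gamma_2(s,t).$$

**Theorem 1.3.** *If $d\ge3$ and $0<s<\frac d2-1$, there is a compact spherical $(s,d-s)$-Furstenberg set $F\subset\mathbb R^d$ with*
$$\dim_{\mathcal H}F\le s+\frac{d^2+2s}{d^2+d-2}<s+1=\gamma_d(s,d-s).$$

Theorem 1.2 refutes Liu's conjecture for all $s<\frac13$ and answers the question of [5] in the negative. Theorem 1.3 shows that the threshold $s_d$ cannot be lowered by as much as $\frac32$. Our method does not locate the threshold exactly; in particular, it does not cover $1<s\le\frac32$ in $\mathbb R^3$. We do not claim that the bounds in Theorems 1.2 and 1.3 are optimal.

We now describe the ideas informally. Write the spheres as graphs. For a discretized configuration, we count the possible values of the position, height, slope and curvature at an incidence, each to its own precision. The exponent of this count is a submodular Lipschitz function of the four precisions. We borrow this kind of limiting branching function from Cohen–Pohoata–Zakharov [2], who introduced it for points and lines.

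Consider caps of width $\delta^a$ and thickness $\delta^c$. The derivatives of the branching function give three densities $u_0,u_1,u_2$ in the $(a,c)$-plane, one each for height, slope and curvature. Viewing $a$ as time, they are transported with speeds $0,1,2$, and submodularity only lets mass slow down or disappear. If $F$ is too small, there are many positions $c$ at which $u_0<1$ at all times. We call them holes. Tangencies correspond to $u_2>0$.

The key point is that for $s>s_d$ no curvature mass can cross a hole. Such mass must be accompanied by so much slope mass that the latter can neither pass the hole nor be absorbed before it. The remaining slope mass obeys a sumset inequality, which comes from the Ren–Wang theorem applied in infinitesimal ranges of scales. An argument from additive number theory then finishes the proof.

Theorem 1.2 rests on the fact that a circle of curvature $\delta^{1/2}$ is a parabola up to an error $O(\delta)$. We use Wolff's lattice example for lines [21] above the scale $\delta^{1/2}$, and Elekes's lattice example for parabolas [4] below it. Lattice examples with several scales also occur in [16].

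**Example 1.4.** For $t\le d$, take a hyperplane Furstenberg set of dimension $\gamma_d(s,t)$, as constructed in [13]. Among $d+1$ affinely independent points, one is avoided by a subfamily of the hyperplanes of full dimension. Inversion about that point gives a spherical $(s,t)$-Furstenberg set of the same dimension.

For $t>d$, let $j=\lceil s\rceil$ and choose $C\subset[0,\frac12]$ of dimension $s+1-j$. The set $C\times\mathbb R^j\times\{0\}$ has dimension $s+1$, and it meets every sphere near the unit sphere in dimension $s$.

Section 2 collects the tools. Theorem 1.1 is proved in Section 3, and Theorems 1.2 and 1.3 in Section 4. Section 5 contains the proof of the sumset lemma.

## 2. Preliminaries

Implicit constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $d$ and on fixed exponents. We write $E^\delta$ for the closed $\delta$-neighbourhood of $E$, and $\operatorname{spt}P$ for the essential support of a function $P$. Vectors are compared coordinatewise, $\vee$ and $\wedge$ are the coordinatewise maximum and minimum, and $\mathbf 1=(1,\dots,1)$.

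**Definition 2.1.** A finitely supported probability measure $\mu$ is *$(\delta,\alpha,C)$-Frostman* if $\mu(B(x,r))\le Cr^\alpha$ for all $x$ and all $r\ge\delta$.

**Remark 2.2.** (i) Call $\iint\max\{|x-y|,\delta\}^{-\alpha}\,d\mu\,d\mu$ the $\alpha$-energy of $\mu$. If a finitely supported probability measure has $\alpha$-energy at most $A$, then by Markov's inequality one of its normalized restrictions is $(\delta,\alpha,O(A))$-Frostman.

(ii) The logarithm of $\prod_i\max\{r,\rho_i\}$ is convex in $\log r$. Hence a bound $\prod_i\max\{r,\rho_i\}\le Ar^\alpha$ holds on an interval as soon as it holds at both endpoints.

The next lemma is [6, Lemma 3.13], whose proof works in every dimension.

**Lemma 2.3.** *A bounded set $E\subset\mathbb R^n$ with $\mathcal H^\alpha_\infty(E)>0$ contains a $\delta$-separated subset whose uniform measure is $(\delta,\alpha,O(1/\mathcal H^\alpha_\infty(E)))$-Frostman.*

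The only deep input is the following form of [19, Theorem 4.1]. It is obtained from the original statement by point–line duality and dyadic pigeonholing of the weights.

**Theorem 2.4** (Ren–Wang). *Given $\alpha\in(0,1]$, $\tau\in(0,2]$, $C\geq1$ and $\epsilon>0$, there is $\eta>0$ such that the following holds for small $\rho$. Let $\mathcal L$ be a set of lines, parametrized by slope and intercept in $[-C,C]^2$, which carries a $(\rho,\tau,\rho^{-\eta})$-Frostman measure. Let $E\subset[-C,C]^2$, and suppose that $E\cap\ell^{C\rho}$ carries a $(\rho,\alpha,\rho^{-\eta})$-Frostman measure for each $\ell\in\mathcal L$. Then $E$ meets at least*
$$\rho^{\,\epsilon-\alpha-\min\{\tau,\,(\alpha+\tau)/2,\,1\}}$$
*squares of the $\rho$-grid.*

We also need a version for functions of the sumset inequalities of Besicovitch [1], Raikov [18] and Mann [12]. It is proved in Section 5.

**Lemma 2.5.** *Let $T,\varkappa>0$, and let $P,Q,R:[0,T]\to[0,1]$ be measurable. Suppose that*

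*(a) $R(x+v)\ge\min\{1,P(x)+Q(v)\}$ for almost all $(x,v)$ with $x+v\le T$, $P(x)>0$ and $Q(v)>0$;*

*(b) $\int_0^vQ\ge\varkappa v$ for all $v\le T$;*

*(c) $0\in\operatorname{spt}P$ and $T\in\operatorname{spt}(1-R)$.*

*Then $\int_0^T(R-P)\ge\varkappa T$.*

## 3. Proof of Theorem 1.1

Write $k=d-1$ and $q=\lfloor d/2\rfloor$. The hypothesis $s>s_d$ says that
$$(2+2/q)(k-s)<k.\tag{3.1}$$
We may assume $t>m$. Then $\gamma_d(s,t)-s$ is the supremum of the numbers $\lambda\in(0,1)$ with
$$\lambda+\max\{m,\ k-s-1+\lambda\}<t.\tag{3.2}$$
Fix such a $\lambda$, and suppose for a contradiction that $\dim_{\mathcal H}F<\gamma<s+\lambda$. We can decrease $s$ and $t$ slightly without changing $m$ or losing these inequalities. So we assume that $\dim_{\mathcal H}K>t$ and that $\dim_{\mathcal H}(F\cap S)>s$ for $S\in K$.

The proof has five steps. Step 1 constructs the branching function, and Step 2 differentiates it. Step 3 proves pointwise inequalities between the derivatives, and Step 4 proves transport inequalities. Step 5 combines them.

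### Step 1. The branching function

By countable stability of dimension and a similarity, we may assume the following. Each $S\in K$ has centre $(o',o_d)$ within distance $1$ of $(0,100d)$, and radius $r$ within $1$ of $100d$. Its lower cap over $[0,1]^k$ is the graph of a function $f_S$, and this cap meets $F$ in dimension greater than $s$.

Put $n_S(x)=(x-o')/r$, so that $\nabla f_S=n_S/\sqrt{1-|n_S|^2}$. For $g=f_S-f_{S'}$ and any $x\in[0,1]^k$,
$$\|g\|_{C^2}\lesssim|S-S'|\lesssim|g(x)|+|\nabla g(x)|+\Big|\frac1r-\frac1{r'}\Big|,\qquad|\nabla g(x)|\sim|n_S(x)-n_{S'}(x)|.\tag{3.3}$$

We discretize as in [10, Section 3, Step 1]. Cover $F$ by small balls with $\sum r_i^\gamma\le1$, sort them by dyadic size, use the subadditivity of Hausdorff content twice, and apply Lemma 2.3. Along a sequence $\delta\to0$ this gives:

- a $\delta$-separated set $V\subset K$ whose uniform measure is $(\delta,t,\delta^{-o(1)})$-Frostman;
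- for each $S\in V$, a $\delta$-separated set $X_S\subset[0,1]^k$ whose uniform measure is $(\delta,s,\delta^{-o(1)})$-Frostman;
- a cover of all the points $(x,f_S(x))$, $x\in X_S$, by $O(\delta^{-\gamma})$ balls of radius $\delta$.

Let $\mu$ be the law of $(S,x)$, where $S\in V$ and then $x\in X_S$ are chosen uniformly.

Let $\mathcal A$ be the convex cone of all $v=(\mathbf a,c,\mathbf b,e)\in\mathbb R^k\times\mathbb R\times\mathbb R^k\times\mathbb R$ with
$$a_j\ge0,\qquad c\le a_j+b_j,\qquad b_i\le a_j+e\qquad\text{for all }i,j.\tag{3.4}$$
It is closed under $\vee$. We say that $(S,x)$ and $(S',x')$ are *$v$-close* if $g=f_S-f_{S'}$ satisfies, for all $j$,
$$|x_j-x_j'|\lesssim\delta^{a_j},\quad|g(x)|\lesssim\delta^c,\quad|\partial_jg(x)|\lesssim\delta^{b_j},\quad|S-S'|\lesssim\delta^e.$$
By Taylor's formula, (3.3) and (3.4), the bounds for $g$ and $\partial_jg$ then hold throughout a box around $x$ with sides $O(\delta^{a_j})$. Thus closeness is symmetric and transitive up to constants.

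Define a partition $\mathcal P_v$ of $\operatorname{spt}\mu$ by recording the following data:

- the grid box with sides $\delta^{a_j}$ that contains $x$, whose lower corner we call $\bar x$;
- the grid intervals of lengths $\delta^c$ and $\delta^{b_j}$ that contain $f_S(\bar x)$ and $\partial_jf_S(\bar x)$;
- the grid cube of side $\delta^e$ that contains $S$.

Points of one cell are $v$-close, and the points $v$-close to a given point occupy $O(1)$ cells. With $\|v\|=\sum|a_j|+|c|+\sum|b_j|+(d+1)|e|$, we obtain:

**(P1)** If $v\le v'$, each cell of $\mathcal P_{v'}$ meets $O(1)$ cells of $\mathcal P_v$, and each cell of $\mathcal P_v$ meets $O(\delta^{-\|v'-v\|})$ cells of $\mathcal P_{v'}$.

**(P2)** The intersection of a cell of $\mathcal P_v$ and a cell of $\mathcal P_{v'}$ meets $O(1)$ cells of $\mathcal P_{v\vee v'}$.

Take a dense sequence $v_1,v_2,\dots$ in $\mathcal A$. Classify the points by the dyadic sizes of the measures of their cells in $\mathcal P_{v_1},\dots,\mathcal P_{v_N}$. If $N\to\infty$ slowly, there are $\delta^{-o(1)}$ classes. Replace $\mu$ by its normalized restriction to the heaviest class. For each $i\le N$, the number of cells of $\mathcal P_{v_i}$ times the largest measure of a cell is now $\delta^{-o(1)}$.

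By (P1) and a diagonal argument, there are a subsequence of scales and a function $H:\mathcal A\to[0,\infty)$ such that, for every fixed $v$,
$$\mathcal P_v\text{ has }\delta^{-H(v)+o(1)}\text{ cells, each of measure at most }\delta^{H(v)-o(1)}.\tag{3.5}$$
Hence all but $o(1)$ of the mass lies in cells of measure $\delta^{H(v)+o(1)}$, and $\mathcal P_v$ has Shannon entropy $(H(v)+o(1))\log\frac1\delta$.

By (P1), $H$ is nondecreasing and $1$-Lipschitz for $\|\cdot\|$. It is independent of $b_j$ where $b_j\le0$, and of $e$ where $e\le0$. By (P1), (P2) and the submodularity of entropy,
$$H(v\vee v')+H(v\wedge v')\le H(v)+H(v')\qquad\text{if }v,\ v',\ v\wedge v'\in\mathcal A.\tag{3.6}$$
In other words, an increment of $H$ in some of the coordinates is a nonincreasing function of the others.

Let $h(a,c,b,e)=H(a\mathbf1,c,b\mathbf1,e)$, and denote its domain by $\mathcal A_0\subset\mathbb R^4$. Put
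$$\pi(a,c)=(a,\ c,\ c-a,\ c-2a),\qquad\phi=h\circ\pi,\qquad\chi(a)=h(a,1,1,1)-h(0,1,1,1).$$
A cell for $(a,1,1,1)$ involves $O(1)$ spheres, so its measure is at most $\delta^{sa-o(1)}/\#V$ when $a\le1$. Thus $\chi(a)\ge sa$. Set $\theta=k-\chi'\in[0,k]$. The three properties of the discretization become
$$\phi(0,c)\ge tc,\qquad\int_0^a\theta\le(k-s)a,\qquad\phi(1,1)\le\gamma\qquad(0\le a,c\le1).\tag{3.7}$$

### Step 2. Differentiation

Call $(a,c)$, with $a>0$, *regular* if $h$ is differentiable at $\pi(a,c)$ relative to $\mathcal A_0$. We then denote its gradient by $(\sigma,u_0,u_1,u_2)$. The image of $\pi$ is a null set, so the next lemma needs a proof.

**Lemma 3.1.** *Almost every $(a,c)$ with $a>0$ is regular.*

*Proof.* For almost every $a>0$, the derivative $\partial_ah(a,\xi)$ exists for all $\xi\in\mathbb Q^3$ with $(a,\xi)\in\operatorname{int}\mathcal A_0$. Fix such an $a$ and consider only such $\xi$. By (3.6) the derivative is nonincreasing in $\xi$.

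Write $\xi(c)=(c,c-a,c-2a)$ and define, with strict inequalities in all coordinates,
$$\sigma^+(c)=\inf_{\xi<\xi(c)}\partial_ah(a,\xi),\qquad\sigma^-(c)=\sup_{\xi>\xi(c)}\partial_ah(a,\xi).$$
If $c<c'$, some $\xi$ lies strictly between $\xi(c)$ and $\xi(c')$. Therefore $\sigma^+(c')\le\sigma^-(c)\le\sigma^+(c)$. So $\sigma^+(c)=\sigma^-(c)=:\sigma$ for all but countably many $c$.

For these $c$, (3.6) traps the increments of $h$ in the first variable between those at fixed $\xi<\xi(c)$ and those at fixed $\xi>\xi(c)$. Consequently,
$$h(a'',\xi')-h(a',\xi')=\sigma(a''-a')+o(w)$$
whenever $(a',\xi')$ and $(a'',\xi')$ are points of $\mathcal A_0$ within distance $w$ of $\pi(a,c)$.

The same argument applies to the last variable. Indeed, on a line $c-2a=e$ the other three coordinates $(a,e+2a,e+a)$ all increase strictly with $a$. Finally, $\phi$ is differentiable almost everywhere by Rademacher's theorem.

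Any $(a',c',b',e')\in\mathcal A_0$ near $\pi(a,c)$ is reached from $\pi(c'-b',c')$, without leaving $\mathcal A_0$, by increasing the first coordinate and then changing the last. Adding the three expansions proves the lemma. $\square$

At regular points, (3.6) gives two further facts:
$$\sigma(a,c)\ge\chi'(a)\ \text{ if }c\le1\text{ and }\chi'(a)\text{ exists},\qquad u_2(a,e+2a)\text{ is nonincreasing in }a.\tag{3.8}$$
Also, $u_1=0$ if $a>c$, and $u_2=0$ if $2a>c$.

### Step 3. Pointwise inequalities

A *$j$-window* of width $w>0$ is a point $v\in\mathcal A$ with
$$c=a_j+b_j,\qquad c+w\le a_i+b_i\quad(i\ne j),\qquad b_i+w\le a_{i'}+e\quad(\text{all }i,i').$$
For $r,r_0,r_1\in[0,1]$ with $r_0\le r+r_1$, let $v[r,r_0,r_1]\in\mathcal A$ be obtained by adding $wr$, $wr_0$, $wr_1$ to $a_j$, $c$, $b_j$ respectively.

**Lemma 3.2.** *Let $\alpha,u'\in(0,1]$ and $0\le u<\min\{1,\alpha+u'\}$. For some $\eta>0$, no window satisfies*
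$$\big|H(v[r,r_0,r_1])-H(v)-w(\alpha r+ur_0+u'r_1)\big|\le\eta w\quad\text{for all such }r,r_0,r_1.$$

*Proof.* Suppose that $v$ is such a window, and put $\rho=\delta^w$. By (3.5) and (P1), there is a cell $\Gamma\in\mathcal P_v$ of measure $\delta^{H(v)+o(1)}$ which meets at most $\rho^{-\alpha-u-O(\eta)}$ cells for $v[1,1,0]$ and at most $\rho^{-u-u'-O(\eta)}$ cells for $v[0,1,1]$.

Fix $(S_0,x^0)\in\Gamma$. To $(S,x)\in\Gamma$, with $g=f_S-f_{S_0}$, attach the number and the line
$$X=\delta^{-a_j}(x_j-x_j^0),\qquad\ell(Y)=\delta^{-c}g(x^0)+\delta^{-b_j}\partial_jg(x^0)\,Y.$$
Both are bounded. The window conditions and Taylor's formula show that $\delta^{-c}g(x)=\ell(X)+O(\rho)$, and that $\delta^{-b_j}\partial_jg(x)$ is within $O(\rho)$ of the slope of $\ell$. These estimates hold for every $x$ in the box of $\Gamma$. So two points of $\Gamma$ are $v[r,r_0,r_1]$-close exactly when
$$|X-X'|\lesssim\rho^r,\qquad|\ell(X)-\ell'(X)|\lesssim\rho^{r_0},\qquad|\operatorname{slope}\ell-\operatorname{slope}\ell'|\lesssim\rho^{r_1}.$$

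Normalize $\mu$ on $\Gamma$, and apply (3.5) to $v[0,r,r]$ and $v[r,1,1]$ for $r\in\eta\mathbb Z\cap[0,1]$. The law of $\ell$ is then $(\rho,u+u',\rho^{-O(\eta)})$-Frostman. Moreover, the probability that $\ell$ lies in a given $\rho$-square and $X$ in a given $\rho^r$-interval is at most $\rho^{u+u'+\alpha r-O(\eta)}$.

The lines occupy at most $\rho^{-u-u'-O(\eta)}$ squares. Discard the squares with less than half the average mass. On each remaining square, the conditional law of $X$ is $(\rho,\alpha,\rho^{-O(\eta)})$-Frostman.

The points $(X,\ell(X))$ occupy at most $\rho^{-\alpha-u-O(\eta)}$ squares. Since $u<\min\{u+u',\ (\alpha+u+u')/2,\ 1\}$, this contradicts Theorem 2.4 when $\eta$ is small. $\square$

**Lemma 3.3.** *At every regular point:*

*(i) if $u_0<1$, then $u_1\le\max\{\lfloor k-\sigma\rfloor,\ k-\sigma-1+u_0\}$;*

*(ii) if $u_2>0$, then $u_1\ge\sigma$.*

*Proof.* Let $v_0=\pi(a,c)=(a,c,b,e)$, which we also regard as a point of $\mathcal A$.

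(i) Along some sequence $w_n\to0$, the functions $(H(v_0+w_n\,\cdot)-H(v_0))/w_n$ converge locally uniformly to a function $H_*$. Its domain is the cone (3.4) without the conditions $a_j\ge0$. It is nondecreasing, $1$-Lipschitz and submodular. Call a parameter *isotropic* if its vector components are multiples of $\mathbf1$. On isotropic parameters, $H_*$ is linear with coefficients $\sigma,u_0,u_1,u_2$. We claim that
$$H_*(\mathbf a,c,\mathbf b,e)=\Sigma(\mathbf a)+u_0c+W(\mathbf b)+u_2e,\qquad\Sigma(r\mathbf1)=\sigma r,\quad W(r\mathbf1)=u_1r.\tag{3.9}$$

Write $\xi=(c,\mathbf b,e)$, and take a chain $r\mathbf1\le\mathbf a\le\mathbf a'\le r'\mathbf1$. The three increments of $H_*(\cdot,\xi)$ along the chain are nonincreasing in $\xi$. For isotropic $\xi$ with $(r\mathbf1,\xi)$ in the domain, their sum is $\sigma(r'-r)$. Any two such $\xi$ have a common upper bound of the same kind, so each increment is constant on them. An arbitrary $\xi$ lies between two of them. Hence the increment from $\mathbf a$ to $\mathbf a'$ is independent of $\xi$ wherever it is defined.

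Thus $H_*$ is $\Sigma(\mathbf a)$ plus a submodular function of $\xi$. Trapping $\mathbf b$ between two multiples of $\mathbf1$ determines the increments of that function in $c$ and in $e$. This proves (3.9).

By the theorems of Rademacher and Fubini, there is $\mathbf z$ such that $\Sigma$ is differentiable at $\mathbf z+r\mathbf1$ and $W$ at $-\mathbf z+r'\mathbf1$ for almost all $r,r'$. We have $\Sigma(\mathbf z+r\mathbf1)=\sigma r+O(|\mathbf z|)$, and similarly for $W$. So, given $\epsilon>0$, we can choose $r,r'$ for which the partial derivatives $\alpha_j\in[0,1]$ of $\Sigma$ and $u_j'\in[0,1]$ of $W$ satisfy
$$\sum\alpha_j\ge\sigma-\epsilon,\qquad\sum u_j'\ge u_1-\epsilon.$$

Fix $j$. Start from $(\mathbf z+r\mathbf1,\ r+r',\ -\mathbf z+r'\mathbf1,\ e)$ with $e$ large, and add $w$ to each $a_i$ with $i\ne j$. This gives a $j$-window on which $H_*$ is affine, with slopes $\alpha_j,u_0,u_j'$, up to an error $o(w)$. For large $n$ it rescales to such a window for $H$. By Lemma 3.2, either $\alpha_ju_j'=0$ or $\alpha_j+u_j'\le u_0$.

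In particular, $\alpha_j+u_j'\le1$ for all $j$. If the second alternative holds for some $j$, then $\sum u_j'\le k-1+u_0-\sum\alpha_j$. Otherwise $\sum u_j'\le\#\{j:\alpha_j=0\}\le\lfloor k-\sum\alpha_j\rfloor$. Let $\epsilon\to0$ and use the right continuity of $\lfloor\cdot\rfloor$.

(ii) This is an entropy form of Kaufman's double counting [9]. For $0<\epsilon<1$ and small $w<a$, put
$$v_1=v_0+w(0,0,1,1),\quad v_2=v_0+w(1,0,1,0),\quad v_3=v_1\vee v_2,\quad v_4=v_2+(0,0,0,\epsilon w).$$
Draw $(S,x)$ from $\mu$. Then draw $(S',x')$ from $\mu$ conditioned on the $\mathcal P_{v_2}$-cell of $(S,x)$. Since $u_2>0$, we have $h(v_4)>h(v_2)$. By (3.5), with probability $1-o(1)$ we have $|S-S'|\ge\delta^{e+\epsilon w}$. As $|g(x)|+|\nabla g(x)|\lesssim\delta^{e+a}$ for $g=f_S-f_{S'}$, (3.3) shows that the radii then satisfy
$$|1/r-1/r'|\gtrsim\delta^{e+\epsilon w}.$$

The map $n_S-n_{S'}$ is affine with derivative $(1/r-1/r')I$, and its value at $x$ is $O(\delta^{b+w})$. On the $\delta^a$-cube containing $x$, it is determined up to $O(\delta^{b+w})$ by the two $\mathcal P_{v_1}$-cells. These two cells therefore confine $x$ to a ball of radius $O(\delta^{a+w-\epsilon w})$. They leave $O(\delta^{-k\epsilon w})$ choices for the two $\mathcal P_{v_3}$-cells.

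Measure entropy in units of $\log\frac1\delta$. By conditional independence, the pair of $\mathcal P_{v_3}$-cells has entropy at least $2h(v_3)-h(v_2)-o(1)$. The two points are $v_0$-close, so the pair of $\mathcal P_{v_1}$-cells has entropy at most $2h(v_1)-h(v_0)+o(1)$. Hence
$$2h(v_3)-h(v_2)\le2h(v_1)-h(v_0)+k\epsilon w.$$
Expanding to first order in $w$ gives $\sigma\le u_1+k\epsilon$. $\square$

Combine Lemma 3.3 with (3.8). For almost every $a\in(0,1)$ and every regular $(a,c)$ with $c\le1$,
$$u_0<1\ \Longrightarrow\ u_1\le\max\{\lfloor\theta(a)\rfloor,\ \theta(a)-1+u_0\}\le\theta(a),\tag{3.10}$$
$$u_2>0\ \Longrightarrow\ u_1\ge k-\theta(a)\ \text{ and }\ u_0\ge1-\theta(a)/q.\tag{3.11}$$
To check the last inequality, we may assume $u_0<1$ and $\theta<q$. Since $k\ge2q-1$, we have $u_1\ge k-\theta>q-1\ge\lfloor\theta\rfloor$. Then (3.10) gives $1-u_0\le2\theta-k\le\theta/q$.

### Step 4. Transport inequalities

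Call a line in the $(a,c)$-plane *good* if almost all of its points with $a>0$ are regular. In any fixed direction, almost every line is good. By the *column* $c$ we mean the line on which the second coordinate equals $c$. On a good column, $\partial_a\phi=\sigma-u_1-2u_2$ almost everywhere. For good columns $c\in(0,1)$ we may therefore define
$$D(c):=\phi(1,c)-\int_0^1\sigma(a,c)\,da=\phi(0,c)-\int_0^1(u_1+2u_2)(a,c)\,da.\tag{3.12}$$
The first expression, (3.7) and (3.8) give $D\le\gamma-s<\lambda$. The second gives $D(c)=O(c)$.

**Lemma 3.4.** *(i) $D$ extends to a nondecreasing function on $[0,1)$ with $D(0)=0$, and $u_0(a,c)\le D'(c)$ for almost all $(a,c)\in(0,1)^2$.*

*(ii) Let $0<e<c<1$ and $T=(c-e)/2$. Suppose that the columns $e$ and $c$ and the lines $\{(a,e+a)\}$ and $\{(a,e+2a)\}$ are good. Then*
$$D(c)-D(e)\ge\int_0^T(2u_0+u_1)(a,e+2a)\,da-\int_T^{2T}u_1(a,c)\,da.$$

*(iii) Let $0<c<y<1$ be good columns, with $u_2(a,c)=0$ for almost all $a\in(0,1)$. Then $u_1(y-b,y)\le u_1(c-b,c)$ for almost all $b\in(0,c)$.*

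*Proof.* Replace $h$ by $\int h(\cdot+\epsilon\zeta)\psi(\zeta)\,d\zeta$, where $\psi$ is a smooth probability density compactly supported in $\operatorname{int}\mathcal A_0$. The new function is smooth and nondecreasing, and its mixed second derivatives are nonpositive by (3.6). As $\epsilon\to0$, its gradient stays bounded and converges to $(\sigma,u_0,u_1,u_2)$ at every regular point. Integrals along good lines therefore pass to the limit, and we may compute with the smooth function.

The chain rule gives $\partial_c\sigma\le0$ and $(\partial_a+2\partial_c)u_2\le0$, as well as
$$J:=\partial_au_0-\partial_c\sigma=-h_{cb}-2h_{ce}-h_{ab}-h_{ae}\ge0,$$
$$(\partial_a+\partial_c)u_1+(\partial_a+2\partial_c)u_2=-J.\tag{3.13}$$
Since $\partial_c\phi\ge u_0$, for every $\tau\in[0,1]$ we have
$$D'(c)\ge u_0(1,c)-\int_\tau^1\partial_c\sigma\,da=u_0(\tau,c)+\int_\tau^1J(a,c)\,da.\tag{3.14}$$

Integrate in $c$ along a good line $a=\tau$ and let $\epsilon\to0$. This gives $D(c_2)-D(c_1)\ge\int_{c_1}^{c_2}u_0(\tau,c)\,dc$ for good columns $c_1<c_2$, which proves (i).

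For (ii), integrate (3.14) over $c'\in[e,c]$ with $\tau=(c'-e)/2$. We get
$$D(c)-D(e)\ge2\int_0^Tu_0(a,e+2a)\,da+\iint_\triangle J,$$
where $\triangle$ is the triangle with vertices $(0,e)$, $(T,c)$ and $(2T,c)$. By (3.13), $J\ge-(\partial_a+\partial_c)u_1$. The triangle is swept out by the segments from $(a,e+2a)$ to $(2T-a,c)$, $0\le a\le T$. Integrating along them gives (ii).

For (iii), take $0<b_1<b_2<c$ such that the parallelogram
$$\{(a,c'):\ c\le c'\le y,\ b_1\le c'-a\le b_2\}$$
has good sides. Integrate (3.13) over it, apply the divergence theorem, and let $\epsilon\to0$. From any point of the parallelogram, moving backwards in the direction $(1,2)$ reaches the column $c$ at a positive value of $a$. By (3.8), $u_2$ therefore vanishes almost everywhere on the four sides. What remains is
$$\int_{b_1}^{b_2}u_1(y-b,y)\,db\le\int_{b_1}^{b_2}u_1(c-b,c)\,db,$$
and (iii) follows. $\square$

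### Step 5. Conclusion

For $0<p\le1$, let $G_p(c)=\sup_{0\le c'\le c}(pc'-D(c'))$. This function is nondecreasing and $p$-Lipschitz. Suppose that $D$ and $G_p$ are differentiable at $c$ and that $G_p'(c)>0$. Then the supremum is attained at $c$ and nowhere else, so
$$G_p'(c)=p-D'(c),\qquad D(c)-D(c')<p(c-c')\quad\text{for all }0\le c'<c.\tag{3.15}$$

Put $\beta=G_1'$. Call a good column $c\in(0,1)$ a *hole* if $\beta(c)>0$ and
$$u_0(a,c)\le1-\beta(c),\qquad u_2(a,c)=0\qquad\text{for almost all }a\in(0,1).$$
The next lemma is the only place where $s>s_d$ is used.

**Lemma 3.5.** *Almost every $c$ with $\beta(c)>0$ is a hole.*

*Proof.* The bound on $u_0$ follows from (3.15) and Lemma 3.4(i). Suppose that $u_2(T,c)>0$ for a set of $T$ of positive measure. We can then choose such a $T$ so that $e=c-2T>0$ and Lemma 3.4(ii) applies.

By (3.8), $u_2(a,e+2a)>0$ for almost all $a<T$. Use (3.11) on this segment and (3.10) on the column $c$. With (3.7) and (3.1), we find
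$$\begin{aligned}D(c)-D(e)&\ge\int_0^T\Big(2-\frac{2\theta}q+k-\theta\Big)-\int_T^{2T}\theta\\&=2T+kT-\frac2q\int_0^T\theta-\int_0^{2T}\theta\\&\ge2T+T\big[k-(2+2/q)(k-s)\big]>c-e.\end{aligned}$$
This contradicts (3.15). $\square$

Since $D(0)=0$ and $D\le\gamma-s<\lambda$, the function $G_\lambda$ is not constant. So (3.15) holds with $p=\lambda$ on a set of points $y$ of positive measure. At each such point, $G_1(y)=y-D(y)$ and
$$D(y)<\lambda y,\qquad\int_{y-v}^y\beta=G_1(y)-G_1(y-v)\ge(1-\lambda)v\quad(0\le v\le y).\tag{3.16}$$
In particular, $\beta(y)>0$ where it is defined. By Lemma 3.5 we can choose $y$ to be a hole.

Set $A(b)=u_1(y-b,y)$ for $0<b<y$. By (3.12), (3.7) and (3.16),
$$\int_0^yA=\phi(0,y)-D(y)>(t-\lambda)y.\tag{3.17}$$
By (3.10), $A(b)\le\theta(y-b)$ almost everywhere. Lemma 3.5, Lemma 3.4(iii) and (3.10) also give
$$A(b)\le\max\{\lfloor\theta(c-b)\rfloor,\ \theta(c-b)-\beta(c)\}\tag{3.18}$$
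for almost all $(b,c)$ with $b<c<y$ and $\beta(c)>0$.

Write $\langle\xi\rangle=\min\{1,\max\{0,\xi-m\}\}$, and define
$$P(b)=\langle A(b)\rangle,\qquad Q(v)=\beta(y-v),\qquad R(b)=\langle\theta(y-b)\rangle.$$
By (3.17) and (3.2), $P$ is not almost everywhere zero. Let $x=\min\operatorname{spt}P$. We check the hypotheses of Lemma 2.5, with $P$ and $R$ translated from $[x,y]$ to $[0,y-x]$.

Suppose that $P(b)>0$, $Q(v)>0$ and $R(b+v)<1$. Then $\lfloor\theta(y-b-v)\rfloor\le m<A(b)$. So (3.18) with $c=y-v$ gives $R(b+v)\ge P(b)+Q(v)$, which is (a). Condition (b) holds with $\varkappa=1-\lambda$ by (3.16). Finally, $y\in\operatorname{spt}(1-R)$ because $\int_0^a\theta\le(k-s)a<(m+1)a$ for all small $a>0$.

The map $\langle\cdot\rangle$ is nondecreasing and $1$-Lipschitz, and $A(b)\le\theta(y-b)$. Hence Lemma 2.5 yields
$$\int_x^y\big(\theta(y-b)-A(b)\big)\,db\ge\int_x^y(R-P)\ge(1-\lambda)(y-x).$$
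Since $A\le m$ almost everywhere on $[0,x]$, we conclude from (3.7) and (3.2) that
$$\int_0^yA\le mx+(k-s-1+\lambda)(y-x)<(t-\lambda)y.$$
This contradicts (3.17) and proves Theorem 1.1. $\blacksquare$

## 4. Proof of Theorems 1.2 and 1.3

Both examples are Cantor constructions. The following lemma reduces them to a single scale.

**Lemma 4.1.** *Let $s,t,\gamma>0$. Suppose that for all $0<s'<s$ and $0<t'<t$ there is $C\ge1$ with the following property. Let $S_0$ be a sphere within distance $\frac12$ of the unit sphere, let $\nu_0$ be a finitely supported probability measure on $S_0$, and let $0<\eta<1/C$. Then for all sufficiently small $\delta$ there are*

- *a set $E\subset\mathbb R^d$ with $\#E\le C\delta^{-\gamma}$, and*
- *a $(\delta,t',C\eta^{-t'})$-Frostman measure $\mu$ on the spheres within distance $C\eta$ of $S_0$,*

*such that for each $S\in\operatorname{spt}\mu$, the points $y$ for which*
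$$S\cap B(y,C\eta)\cap E^{C\delta}\ \text{ carries a }(\delta,s',C\eta^{-s'})\text{-Frostman measure}\tag{4.1}$$
*have $\nu_0$-measure at least $1/C$. Then there is a compact spherical $(s,t)$-Furstenberg set of dimension at most $\gamma$.*

*Proof.* Take $s'_n\uparrow s$ and $t'_n\uparrow t$, with increasing constants $C_n\ge2$. We build a tree of spheres $S$, each carrying a probability measure $\nu_S$, and a probability measure $\mu_n$ on the $n$-th generation. Generation $0$ is the unit sphere, carrying a point mass.

To form generation $n$, apply the hypothesis with $(\eta,\delta)=(\delta_{n-1},\delta_n)$ to each pair $(S_0,\nu_{S_0})$ of generation $n-1$. Distribute the mass of $S_0$ among its children according to $\mu$. For a child $S$, restrict $\nu_{S_0}$ to the points satisfying (4.1), normalize, and replace each atom by the measure in (4.1). This defines $\nu_S$. Let $E_n$ be the union of the sets $E$ used at this stage.

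Choose $\delta_n$ to decrease so fast that
$$\sum_{j>n}C_j\delta_{j-1}\le2C_{n+1}\delta_n\le\tfrac12,\qquad\prod_{j\le n+2}C_j=\delta_n^{-o(1)},\qquad\#E_n\le\delta_n^{-\gamma-o(1)}.$$
The compact set $F=\bigcap_{n\ge1}E_n^{3C_{n+1}\delta_n}$ then has dimension at most $\gamma$.

Fix $t'<t$, and let $n$ be so large that $t'_n\ge t'$. If $\mu_{n-1}$ is $(\delta_{n-1},t',A)$-Frostman, then a ball of radius $r\ge\delta_n$ has $\mu_n$-measure at most
$$A(r+C_n\delta_{n-1})^{t'}\min\{1,\ C_n(r/\delta_{n-1})^{t'}\}\le C_n^{O(1)}Ar^{t'}.$$
By induction, $\mu_n$ is $(\delta_n,t',\delta_{n-1}^{-o(1)})$-Frostman. The limit measure therefore gives mass at most $r^{t'-o(1)}$ to balls of radius $r\in[\delta_n,\delta_{n-1}]$. So the set $K$ of limits of branches has dimension at least $t$.

The same calculation applies to the measures $\nu_S$ along any branch. Their limit is supported on the intersection of $F$ with the limit sphere, so this intersection has dimension at least $s$. $\square$

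In the two proofs below, implicit constants do not depend on $\eta$, and $\delta$ is small in terms of $\eta$.

*Proof of Theorem 1.2.* Put
$$\alpha=\min\Big\{s,\ \frac{2s}5+\frac t{30}\Big\},\qquad\gamma=s+\frac{5t}{12}+\frac{3\alpha}2.$$
Then $\gamma$ is the minimum in the statement, and $s/2\le\alpha\le t/6$ because $t>3s$. We verify the hypothesis of Lemma 4.1.

Some quarter of $S_0$ has $\nu_0$-measure at least $\frac14$. A Möbius map sends $S_0$ to the horizontal axis and this quarter to $[0,1]\times\{0\}$. It is bi-Lipschitz, with absolute constants, near that arc. It is also bi-Lipschitz on the circles near $S_0$, if their images are parametrized by their $2$-jets at $x=0$. So we may work near the horizontal axis.

Let $\epsilon=\delta^{1/2}$, and choose powers of two
$$N_0\sim\delta^{-\alpha},\qquad N_1\sim\delta^{\alpha-s},\qquad L\sim\delta^{\alpha/2-t/4},\qquad U\sim\delta^{\alpha-t/6},$$
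with $N_1=1$ if $\alpha=s$. Using $\alpha\le t/6$ and $t\le\frac32$, we have
$$L^2N_0\sim(UN_0)^3\sim\epsilon^{-t},\qquad N_1,\ LN_0,\ UN_0^2\lesssim\epsilon^{-1}.\tag{4.2}$$

*The circles.* Write $\Lambda(n)=\frac1n\mathbb Z\cap[0,1)$. Consider the polynomials
$$g(x)=c_0+p_0x+\epsilon(c_1+p_1x+a_1x^2),$$
where
$$c_0\in\Lambda(LN_0)\cap[0,\eta],\quad p_0\in\Lambda(L)\cap[0,\eta],\quad c_1\in\Lambda(UN_0^2),\quad p_1\in\Lambda(UN_0),\quad a_1\in\Lambda(U).$$
Let $f$ be the function on $[0,2]$ whose graph lies on the osculating circle (or line) of $g$ at $0$. Then $f''=O(\epsilon)$, and constant curvature gives
$$f'''=\frac{3f'(f'')^2}{1+(f')^2}=O(\delta).$$
Thus $|f-g|\lesssim\delta$ on $[0,2]$.

Let $\mu$ be the law of this circle when the five parameters are chosen uniformly. By (4.2), a ball of radius $r$ has $\mu$-measure
$$\lesssim\eta^{-2}\prod_{i=0}^1\max\Big\{r,\frac1{LN_0^i}\Big\}\quad(\epsilon\le r\le\eta),\qquad\lesssim\eta^{-2}\epsilon^t\prod_{i=0}^2\max\Big\{\frac r\epsilon,\frac1{UN_0^i}\Big\}\quad(\delta\le r\le\epsilon).$$
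At $r=\eta,\epsilon,\delta$ these bounds are comparable to $1$, $\eta^{-2}\epsilon^t$ and $\eta^{-2}\delta^t$. By Remark 2.2(ii), $\mu$ is $(\delta,t',O(\eta^{-t'}))$-Frostman.

*The points.* Given $\xi\in[0,1]$, choose $x=x_0+\epsilon x_1$, with $x_0\in\frac1{N_0}\mathbb Z\cap[\xi,\xi+\eta]$ and $x_1\in\Lambda(N_1)$ uniform. The point $(x,f(x))$ lies within $O(\eta)$ of $(\xi,0)$. We have $N_0\gtrsim\epsilon^{-s}$ and $N_0N_1\sim\delta^{-s}$. So the same argument shows that the law of this point is $(\delta,s',O(\eta^{-s'}))$-Frostman. Moreover,
$$f(x)=(c_0+p_0x_0)+\epsilon\,(p_0x_1+c_1+p_1x_0+a_1x_0^2)+O(\delta).$$

The first bracket is a bounded multiple of $1/(LN_0)$. The second takes $O(UN_0^2)$ values. Indeed, either $\alpha=s$ and $x_1=0$, or $\alpha=\frac{2s}5+\frac t{30}$ and the powers of two $LN_1$ and $UN_0^2$ are comparable. Hence all the points, for all the circles and all $\xi$, lie within $O(\delta)$ of one set $E$ with
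$$\#E\lesssim N_0N_1\cdot LN_0\cdot UN_0^2\sim\delta^{-\gamma}.$$
Lemma 4.1 now applies. The strict inequality in the theorem holds because $\frac{3s+t}2-\frac{8s}5-\frac{7t}{15}=\frac{t-3s}{30}$. $\blacksquare$

*Proof of Theorem 1.3.* Let $t=d-s$ and $\lambda=\frac{d^2+2s}{d^2+d-2}<1$. Choose integers $M\sim\delta^{-(s+\lambda)/d}$ and $L\sim\delta^{-d(1-\lambda)}$. Then
$$LM^2\sim\delta^{-\lambda},\qquad M^{d-2}/L\sim\delta^{-s},\qquad L^{d+1}M^d\sim\delta^{\lambda-t}.$$
We verify the hypothesis of Lemma 4.1 with $\gamma=s+\lambda$ and $E=\frac1M\mathbb Z^d\cap B(0,3)$.

*The spheres.* Write spheres as $\{z:|z|^2-\xi\cdot z=\rho\}$, and let $(\xi_0,\rho_0)$ represent $S_0$. Choose a prime $p\in[L,2L]$ uniformly. Then choose $S=(\xi,\rho)$ uniformly among the points of $\frac1{pM}\mathbb Z^d\times\frac1{pM^2}\mathbb Z$ in the cube $(\xi_0,\rho_0)+[-\eta,\eta]^{d+1}$.

Let $(p',S')$ be an independent copy. The event $p=p'$ has probability $O(\log L/L)$. If $p\ne p'$, each coordinate of $\xi-\xi'$ lies in $\frac1{pp'M}\mathbb Z$. It takes any given value with probability $O(1/(\eta L^2M))$, because $jp'-j'p$ determines $j$ modulo $p$. It follows that for $\delta\le r\le\eta$,
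$$\mathbb P(|S-S'|\le r)\lesssim\eta^{-d-1}\max\Big\{r^d,\ \frac{\log L}{L^{d+1}M^d}\Big\}\max\{r,\delta^\lambda\}.$$
The right side is comparable to $1$ at $r=\eta$, and to $\eta^{-d-1}\delta^t\log L$ at $r=\delta$. Apply Remark 2.2(ii) with an exponent between $t'$ and $t$. It shows that the law of $S$ has $t'$-energy $O(\eta^{-t'})$.

*The points.* Fix $y\in S_0$, and let $E_y=E\cap B(y,c\eta)$ with $c>0$ a small constant. For $z\in E_y$, the number $|z|^2-\xi\cdot z$ belongs to $\frac1{pM^2}\mathbb Z$. It is within $\eta$ of $\rho_0$ when $|\xi-\xi_0|\le c\eta$. So $\mathbb P(z\in S)\sim1/(\eta LM^2)$, and
$$\mathbb E\,\#(E_y\cap S)\sim\mathcal N:=\eta^{d-1}\delta^{-s}.$$

For distinct $z,z'\in E_y$, write $M(z-z')=jw$, with $j\ge1$ and $w\in\mathbb Z^d$ primitive. If both points lie on $S$, then $(\xi-z-z')\cdot w=0$. This has two consequences.

First, $w$ makes an angle $O(\eta)$ with the tangent plane of $S_0$ at $y$. There are $O(\eta R^d+R^{d-1})$ such $w$ with $|w|\sim R$.

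Second, $pM\xi$ lies in one coset of the lattice $w^\perp\cap\mathbb Z^d$. This lattice has covolume $|w|$, and it contains $d-1$ independent vectors of length at most $|w|\lesssim\eta M$. Therefore
$$\mathbb P(z,z'\in S)\lesssim\frac1{\eta LM^2}\cdot\frac1{\eta LM|w|}.$$

Sum over $z$, $j$ and $w$, using $d\ge3$. For $r\le\eta$, the expected number of pairs of distinct points of $E_y\cap S$ within distance $r$ is
$$\lesssim\frac{\mathcal N}{\eta LM}\big(\eta(rM)^{d-1}+(rM)^{d-2}\log M\big)\lesssim\mathcal N^2(r/\eta)^{d-2}.$$
Thus $\#(E_y\cap S)$ has second moment $O(\mathcal N^2)$. Since $s'<s<d-2$, the counting measure on $E_y\cap S$ has expected $s'$-energy
$$\lesssim\mathcal N\delta^{-s'}+\mathcal N^2\eta^{-s'}\lesssim\mathcal N^2\eta^{-s'}.$$
By the Paley–Zygmund and Markov inequalities and Remark 2.2(i), (4.1) holds with probability at least some $c_1\sim1$.

Average over $y$ with respect to $\nu_0$. With probability at least $c_1/2$, the sphere $S$ satisfies (4.1) for a set of $y$ of measure at least $c_1/2$. Condition on this event and apply Remark 2.2(i) to obtain $\mu$. Lemma 4.1 completes the proof. $\blacksquare$

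## 5. Proof of Lemma 2.5

We adapt the classical method of cutting an interval into blocks, as in [1]. Let $\mathsf P=\operatorname{spt}P$ and $\mathsf H=\operatorname{spt}(1-R)$. We claim that for every $p\in\mathsf P$ and every $c\in\mathsf H$,
$$R(p+v)\ge Q(v)\ \text{ for a.e. }v\le T-p,\qquad1-P(c-v)\ge Q(v)\ \text{ for a.e. }v\le c.\tag{5.1}$$
By (a), this holds for almost every $p$ with $P(p)>0$ and almost every $c$ with $R(c)<1$. It extends to the supports because translation is continuous in $L^1$.

**Lemma 5.1.** *We have $R-P\ge\varkappa$ almost everywhere on $\mathsf P\cap\mathsf H$.*

*Proof.* Let $x\in\mathsf P\cap\mathsf H\cap(0,T)$ be a Lebesgue point of $P$ and $R$ at which (a) holds for almost all $v$. Average (5.1) over $v\in[0,w]$, use (b), and let $w\to0$. This gives $R(x)\ge\varkappa$ and $1-P(x)\ge\varkappa$, which suffices if $P(x)=0$ or $R(x)=1$.

Otherwise, $R(x+v)<1$ for all $v\in[0,w]$ outside a set of measure $o(w)$. For almost all of these $v$, (a) gives $Q(v)\le\max\{0,R(x+v)-P(x)\}$. Averaging again yields $\varkappa\le R(x)-P(x)$. $\square$

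**Lemma 5.2.** *Let $p\le c\le p'\le T$, with $p\in\mathsf P$ and $c\in\mathsf H$. If $(p,c)$ misses $\mathsf H$ and $(c,p')$ misses $\mathsf P$, then $\int_p^{p'}(R-P)\ge\varkappa(p'-p)$.*

*Proof.* By (5.1) and (b),
$$\int_p^{p'}(R-P)=\int_p^c(1-P)+\int_c^{p'}R\ge\int_0^{c-p}Q+\int_{c-p}^{p'-p}Q\ge\varkappa(p'-p).\qquad\square$$

*Proof of Lemma 2.5.* By Lemma 5.1, it suffices to show that $\int_I(R-P)\ge\varkappa|I|$ for each component $I=(x,x')$ of $(0,T)\setminus(\mathsf P\cap\mathsf H)$. By (c), we have $x\in\mathsf P$ and $x'\in\mathsf H$.

Call $p\in\mathsf P\cap I$ a *cut point* if there is $c\in\mathsf H\cap I$ with $c<p$ such that $(c,p)$ misses $\mathsf P\cup\mathsf H$. An accumulation point of cut points would belong to both closed sets $\mathsf P$ and $\mathsf H$, so there is none in $I$. The cut points therefore divide $I$ into at most countably many intervals $(p,p')$. Each of them has $p\in\mathsf P$ and $\mathsf H\cap(p,p']\ne\emptyset$.

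Inside such an interval, no point of $\mathsf H$ is followed by a point of $\mathsf P$, since this would create another cut point. So Lemma 5.2 applies with $c=\inf(\mathsf H\cap(p,p'])$. Summing over the intervals completes the proof. $\blacksquare$
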